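\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\ou}{\underline u}
\newcommand{\oO}{\overline\Omega}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title[Global Schauder estimates for complex Hessian equations]
{On global Schauder estimates for solutions to the complex Hessian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove $C^{2,\alpha}$ regularity up to the boundary for the complex
$k$-Hessian equation, $2\le k\le n$, with a positive $C^\alpha$ right hand
side. The domain may be any smooth bounded domain in $\C^n$ on which a
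subsolution exists, or a strongly pseudoconvex domain with $C^3$ boundary and
$C^3$ boundary values. Dini continuity of the right hand side is enough to
bound the full real Hessian. These results were known for the complex
Monge-Amp\`ere equation on strongly pseudoconvex domains with H\"older right
hand side.
\end{abstract}

\maketitle

\section{Statement of the main results}

This paper proves Schauder estimates up to the boundary for the complex
$k$-Hessian equation when the right hand side is only H\"older continuous and
the domain need not be pseudoconvex. We begin with the notation and the
structural assumptions.

Identify $\C^n$ with $\R^{2n}$ and let $J$ be multiplication by $\sqrt{-1}$.
For a real symmetric $2n\times 2n$ matrix $X$, put
$$X[e]:=Xe\cdot e,\qquad X^c:=\tfrac12(X+J^TXJ).$$
Then $X^c$ is a Hermitian form on $\C^n$, and $(D^2u)^c$ is twice the complex
Hessian of $u$. We write $\sigma_j(X)$ for the $j$-th elementary symmetric
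function of the $n$ eigenvalues of $X^c$. Fix $2\le k\le n$, let
$$\Gamma:=\{X:\ \sigma_1(X)>0,\dots,\sigma_k(X)>0\},$$
and call $u\in C^2(\oO)$ \emph{admissible} if $D^2u\in\Gamma$ on $\oO$. If $H$
is a complex hyperplane, $X|_H$ is the restriction of the form $X^c$ to $H$,
and $X|_H\in\Gamma'$ means that $\sigma_1,\dots,\sigma_{k-1}$ are positive at
its $n-1$ eigenvalues. The problem we study is
\begin{equation}\label{DP}
\sigma_k(D^2u)=f\quad\text{in }\Omega,\qquad u=\varphi\quad\text{on }\p\Omega .
\end{equation}
For $k=n$ it is the complex Monge-Amp\`ere equation.

Let $\Omega\subset\C^n$ be a bounded $C^3$ domain and let $\delta\in(0,1)$.
Assume that
\begin{equation}\label{A1}
\delta\le f\le\delta^{-1},\qquad |f(x)-f(y)|\le\mu(|x-y|),\qquad
\int_0^1\frac{\mu(t)}{t}\,dt<\infty,
\end{equation}
where $\mu\in C[0,\infty)\cap C^1(0,\infty)$ is concave and increasing. Assume
that there is an admissible $\ou\in C^3(\oO)$ with
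\begin{equation}\label{A2}
\sigma_k(D^2\ou)\ge\delta\ \text{ and }\ \ou\le u\quad\text{in }\Omega,\qquad
\ou=u\quad\text{on }\p\Omega .
\end{equation}
Finally, assume that at each $x_0\in\p\Omega$, with $H$ the complex tangent
space of $\p\Omega$ at $x_0$,
\begin{equation}\label{A3}
(D^2u(x_0)-\delta I)|_H\in\Gamma'.
\end{equation}
Our first result bounds all real second derivatives.

\begin{theorem}\label{C11}
Let $u\in C^2(\oO)$ be an admissible solution of \eqref{DP} for which
\eqref{A1}--\eqref{A3} hold. Then
$$\|D^2u\|_{L^\infty(\Omega)}\le C,$$
where $C$ depends only on $n,\delta,\mu$, $\|\ou\|_{C^3(\oO)}$, the diameter of
$\Omega$ and the $C^3$ bounds of $\p\Omega$.
\end{theorem}

The classical second derivative estimates for \eqref{DP} are due to
Caffarelli-Kohn-Nirenberg-Spruck \cite{CKNS} and Guan \cite{G} for $k=n$, and
to Li \cite{Li} and Collins-Picard \cite{CP} for general $k$. They
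differentiate the equation twice. Condition \eqref{A3} corresponds to the
quadratic separation condition in the real theory of Savin \cite{S} and
Le-Savin \cite{LS}. It will be verified, not assumed, in the two theorems
below.

\begin{remark}
Continuity of $f$ is not enough for a Hessian bound. In a small ball around
$0$, the function $|z|^2+\mathrm{Re}(z_1^2)\log\log(1/|z|)$ has smooth boundary
values and a continuous positive definite complex Hessian, but its real Hessian
is unbounded.
\end{remark}

From Theorem \ref{C11} we deduce the global Schauder theory of \eqref{DP}.

\begin{theorem}\label{sub}
Let $\Omega\subset\C^n$ be a smooth bounded domain, $\varphi\in C^\infty(\oO)$,
and $0<f\in C^\alpha(\oO)$ with $0<\alpha<1$. Suppose that there is an
admissible $\ou\in C^2(\oO)$ with
$$\sigma_k(D^2\ou)\ge f\quad\text{in }\Omega,\qquad
\ou=\varphi\quad\text{on }\p\Omega .$$
Then \eqref{DP} has a unique admissible solution, and it belongs to
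$C^{2,\alpha}(\oO)$. Its norm is bounded in terms of
$n,\alpha,\Omega,\varphi,\ou,\min f$ and $\|f\|_{C^\alpha(\oO)}$.
\end{theorem}

\begin{theorem}\label{psc}
Let $\Omega\subset\C^n$ be a bounded strongly pseudoconvex domain with $C^3$
boundary, $\varphi\in C^3(\oO)$, and $0<f\in C^\alpha(\oO)$ with $0<\alpha<1$.
Then \eqref{DP} has a unique admissible solution, and it belongs to
$C^{2,\alpha}(\oO)$. Its norm is bounded in terms of
$n,\alpha,\Omega,\varphi,\min f$ and $\|f\|_{C^\alpha(\oO)}$.
\end{theorem}

For the real Monge-Amp\`ere equation, global Schauder estimates were proved by
Trudinger-Wang \cite{TW} and Savin \cite{S}, and for the real $k$-Hessian
equation by Lyu \cite{Ly}. In the complex setting the closest result is that of
Huang-Zhang \cite{HZ}, which is the case $k=n$ of Theorem \ref{psc}. Their proof
uses integral estimates along an auxiliary parabolic flow and Green function
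estimates. For complex Hessian equations without boundary conditions, see
\cite{Her} and its references for closed manifolds, and Jin-Liu-Zhang
\cite{JLZ} for interior regularity. To our knowledge, Theorem \ref{psc} is new
for $2\le k<n$, and Theorems \ref{C11} and \ref{sub} are new for every $k$,
including $k=n$.

\begin{remark}
The subsolution hypothesis in Theorem \ref{sub} is also necessary, since a
solution is a subsolution. If $f$ is only Dini continuous in Theorem \ref{sub}
or \ref{psc}, the approximations of Section \ref{schauder} converge along a
subsequence to a viscosity solution in $C^{1,1}(\oO)$.
\end{remark}

\begin{remark}
For $k=n$, the class $C^3$ in Theorem \ref{psc} cannot be replaced by
$C^{2,1}$. Indeed, Wang's real counterexamples \cite{W1} give complex ones under
the substitution $x_j=\log|z_j|$.
\end{remark}

The proof has parallels with the method of Le-Savin \cite{LS}, which goes back to
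Caffarelli \cite{C}. They obtain a boundary gradient estimate for a linearized
equation with a rough right hand side by working in the anisotropic geometry of
the potential and summing the errors over all scales. They then combine the
resulting expansions at boundary points with an interior estimate. Like them, we seek a
boundary gradient estimate, here for the tangential derivatives of $u$. These formally solve the linearized
equation with a derivative of $f$ on the right.

Neither sections nor affine invariance are available for \eqref{DP}. Moreover,
if $\nu$ is the normal, the tangential direction $J\nu$ may be as degenerate as
$\nu$ itself. We therefore measure tangential displacements in a norm that
depends on the distance to the boundary and on $M=\|D^2u\|_{L^\infty}$. The sum
over scales is built into a concave profile, in the manner of Ishii-Lions
\cite{IL}. This gives an expansion at each boundary point with remainder
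$o(M)|x-x_0|^2$, and a maximum principle in three points then bounds $M$. A
three-point maximum principle was used earlier by Hung-Liu-Trudinger \cite{HLT}
for interior estimates for the real $\sigma_2$ and Monge-Amp\`ere equations with
Dini right hand side.

Section \ref{bdry} contains the boundary gradient estimate. Theorem \ref{C11} is
proved in Section \ref{global}, and Theorems \ref{sub} and \ref{psc} in Section
\ref{schauder}.

\section{Boundary gradient estimates}\label{bdry}

Throughout Sections \ref{bdry} and \ref{global}, $u$ is as in Theorem
\ref{C11}. \emph{The letters $c,C$ stand for positive constants that depend only
on the quantities listed in that theorem; such constants are called universal.}

Put $F:=\sigma_k^{1/k}$ and $g:=f^{1/k}$, so that $F(D^2u)=g$. After multiplying
$\mu$ by a constant, it is a modulus of continuity for $g$. Let
$$\gamma(r):=\int_0^r\frac{\mu(t)}t\,dt .$$
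Since $\mu(t)/t$ is nonincreasing, we have $\mu\le\gamma$.

We use the following standard facts; see \cite{CNS,W2}. The set $\Gamma$ is an
open convex cone, it is stable under addition of nonnegative matrices, and
$\tr X>0$ in $\Gamma$. On $\Gamma$ the function $F$ is increasing, concave,
homogeneous of degree one and invariant under unitary conjugation. In particular
it is superadditive. If $X\in\Gamma$, then $X|_H\in\Gamma'$ for every complex
hyperplane $H$. For a unit vector $e$ and $H=\{e,Je\}^\perp$,
\begin{equation}\label{rank1}
\sigma_j(X+t\,e\otimes e)=\sigma_j(X)+\tfrac t2\,\sigma_{j-1}(X|_H).
\end{equation}
Finally, if $X|_H\in\Gamma'$, Maclaurin's inequality gives
\begin{equation}\label{mac}
\sigma_k(X|_H)\le C\sigma_{k-1}(X|_H)^{k/(k-1)}.
\end{equation}

The next lemma is the form of ellipticity that we need.

\begin{lemma}\label{gain}
Let $X\in\Gamma$ and $P\ge0$ satisfy $c\le F(X)\le F(X+P)\le C$. Suppose that
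$X\le QI$ with $Q\ge1$. Then, for $e\ne0$,
\begin{equation}\label{gain1}
F(X+P)-F(X)\ge \frac{c\,P[e]}{Q|e|^2}.
\end{equation}
If also $X\le Q'I$ on a complex hyperplane $H$, with $Q'\ge1$, then
\begin{equation}\label{gain2}
F(X+P)-F(X)\ge \frac{c\,P[e]}{Q'|e|^2+Q\dist(e,H)^2}.
\end{equation}
\end{lemma}

\begin{proof}
Use unitary coordinates in which $X^c$ is diagonal, with eigenvalues
$\lambda_1\ge\dots\ge\lambda_n$. Let $A_i:=\sigma_{k-1}(\lambda|i)>0$, where
$(\lambda|i)$ is $\lambda$ with $\lambda_i$ omitted. By \eqref{mac},
$$c\le\sigma_k(\lambda)=\lambda_iA_i+\sigma_k(\lambda|i)
\le\lambda_i^+A_i+CA_i^{k/(k-1)},$$
and hence $1/A_i\le C(1+\lambda_i^+)$.

We may assume $P[e]>0$. Let $\xi:=P^ce/\sqrt{P^c[e]}$. Then $P^c\ge\xi\xi^*$ and
$|\xi^*e|^2=P^c[e]\ge P[e]/2$. Since $\sigma_k$ is affine in rank one
directions, the Cauchy-Schwarz inequality gives
$$\sigma_k(X+P)-\sigma_k(X)\ge\sum_iA_i|\xi_i|^2
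\ge\frac{c\,P[e]}{\sum_i(1+\lambda_i^+)|e_i|^2}.$$
This proves \eqref{gain1}.

Under the second hypothesis $\lambda_2\le Q'$. Also
$\lambda_2+\dots+\lambda_n>0$ because $k\ge2$, so $\lambda_n\ge-nQ'$. Thus the
form $X^c+nQ'I$ is nonnegative. Splitting $e$ along $H\oplus H^\perp$, we get
$$\sum_i\lambda_i^+|e_i|^2\le(X^c+nQ'I)[e]\le CQ'|e|^2+2Q\dist(e,H)^2,$$
which proves \eqref{gain2}.
\end{proof}

For $r>0$, define the concave profile $\omega=\omega_r$ on $[0,\infty)$ by
$$\omega(0)=0,\qquad \omega'(s)=\frac12+\frac1{2(1+\chi(s))},\qquad
\chi(s):=\frac{\gamma(s)}{\gamma(r)}+\sqrt{\frac sr}.$$
We have $s\chi'\le\chi$ everywhere and $\chi\le2$ on $[0,r]$. Therefore
\begin{equation}\label{om}
\tfrac12\le\omega'\le1,\qquad 0<-s\omega''\le\tfrac18,\qquad
-\omega''(s)\ge\frac1{36}\Big(\frac{\mu(s)}{\gamma(r)s}+\frac1{\sqrt{rs}}\Big)
\ \text{ for } s\le r .
\end{equation}

Let $d$ be the signed distance to $\p\Omega$, positive in $\Omega$. It is $C^3$
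near $\p\Omega$. Extend $\ou$ to a $C^3$ function on $\C^n$, and put
$v:=u-\ou$. As $u$ is subharmonic, it lies below the harmonic function with the
same boundary values. Hence
\begin{equation}\label{v}
0\le v\le Cd\quad\text{in }\oO .
\end{equation}

\begin{lemma}\label{lip}
We have $|u(x)-u(y)|\le C|x-y|$ for all $x,y\in\oO$.
\end{lemma}

\begin{proof}
Let $r<1$ be small and $L=C/r$ with $C$ large. Suppose that
$u(x)-u(y)-L\omega_r(|x-y|)$ has a positive maximum on $\oO\times\oO$. By
\eqref{v}, at the maximum $x,y\in\Omega$ and $0<h:=|x-y|<r$. With $e=(x-y)/h$,
the second order conditions give
$$P:=D^2u(y)-D^2u(x)\ge0,\qquad P[e]\ge4L|\omega''(h)|,\qquad
D^2u(x)\le (L/h)I .$$
By \eqref{gain1} and \eqref{om},
$$\mu(h)\ge g(y)-g(x)\ge ch|\omega''(h)|\ge c\mu(h)/\gamma(r).$$
This is false for a small universal $r$.
\end{proof}

From now on $M:=\sup_\Omega\|D^2u\|$, where $\|\cdot\|$ is the operator norm.
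The main estimate of the paper is the following.

\begin{proposition}\label{key}
There are universal $r_0,M_0,C_0$ with the following property. Suppose
$M\ge M_0$ and let $\e:=C_0\gamma(M^{-1/2})$. If $0<d(z)<r_0$ and
$\xi\perp\nabla d(z)$, then
\begin{equation}\label{tang}
|\nabla v(z)\cdot\xi|\le
\e\, d(z)\big(\sqrt M\,|\xi|+M\,|\xi\cdot J\nabla d(z)|\big).
\end{equation}
\end{proposition}

Note that $\e\to0$ as $M\to\infty$. Enlarging $C_0$, we may also assume
$\e\sqrt M\ge1$.

\begin{proof}
Let $0\in\p\Omega$, $\nu:=\nabla d(0)$, $T:=\nu^\perp$ and
$H:=\{\nu,J\nu\}^\perp$. We first introduce a barrier, a family of motions and a
test function.

\smallskip
\emph{The barrier.} Following Guan \cite{G}, let
$$\psi:=v+\tau d-Ld^2+\tau|z|^2,\qquad S:=D^2u-D^2\psi
\qquad\text{in }\oO\cap \overline B_{r_0},$$
where $8Lr_0\le\tau$ and $r_0\le1/16$. Then
$$S-\tau I\ge D^2\ou-C\tau I+2L\,\nabla d\otimes\nabla d .$$
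Choose $\tau$ so small that $D^2\ou-C\tau I$ stays in a compact subset of
$\Gamma$. Next choose $L$ large, using \eqref{rank1}, and then $r_0$ small. We
obtain
\begin{equation}\label{bar}
S-\tau I\in\Gamma,\qquad F(S-\tau I)\ge g+1,\qquad
\tfrac\tau2(d+|z|^2)\le\psi\le C(d+|z|^2)\le\tfrac12 .
\end{equation}

\smallskip
\emph{The motions.} These are unitary versions of the rotations in \cite{CNS}.
For $p\in T$ we have $D^2d(0)p\perp\nu$. Hence there is a skew-Hermitian matrix
$A_p$, depending linearly on $p$, with $A_p\nu=D^2d(0)p$ and $\|A_p\|\le C|p|$.
Let $Z_p(z):=p+A_pz$, and let $\Phi_p$ be the time one map of this vector field.
It is an affine map with unitary linear part. The choice of $A_p$ cancels the
linear term of $Z_p\cdot\nabla d$. So, for $|z|,|p|\le r_0$,
\begin{equation}\label{mot}
|Z_p\cdot\nabla d|\le C|p||z|^2,\quad |\Phi_pz-z|\le C|p|,\quad
|d(\Phi_pz)-d(z)|\le C|p|(|z|+|p|)^2 .
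\end{equation}

\smallskip
\emph{The test function.} We shall choose $\eta<1$ small, then $K$ large, and
finally $M_0$ large. Until the Claim below is proved, $c$ and $C$ do not depend
on these three constants. Put
$$\ell:=M^{-1/2},\quad r:=\eta\ell,\quad N:=K\gamma(r)/r,\quad
\omega:=\omega_r,\quad \beta(t):=\ell\,\omega(t/\ell).$$
Then $t/2\le\beta(t)\le t$ and $N\ge K\mu(1)$. We take $M_0$ so large that
$K\gamma(r)\le\eta$, that is, $N\le\eta/r$.

Write $p\in T$ as $p=a+bJ\nu$ with $a\in H$, and define
$$|p|_\theta^2:=|a|^2+\frac{b^2}{\theta+\ell^2},\qquad
\Psi(t,p):=N\theta\,\omega(s),\quad\text{where }\theta=\beta(t),\ s=|p|_\theta .$$
For $t\le1/2$ and $M\ge2$ we have $|p|\le s$.

Let $\Psi'$ and $\Psi''$ be the first two derivatives of
$\sigma\mapsto\Psi(t,\sigma p)$ at $\sigma=1$. For $t>0$ and $p\neq0$,
\begin{gather}
\tfrac18Ns\le\Psi_t\le Ns,\qquad \Psi_{tt}\le\tfrac14Ns\,\beta''(t)<0,\label{Ps1}\\
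0\le\Psi'\le N\theta s,\qquad \Psi''=N\theta s^2\omega''(s),\qquad
|\Psi'_t|\le2Ns .\label{Ps2}
\end{gather}
To see this, put $y=b^2/(\theta+\ell^2)$ and $h(y)=\omega(\sqrt{|a|^2+y})$. The
function $h$ is concave and increasing, and $yh'\le\omega(s)/2$. Thus
$$\p_\theta(\theta h)=h-\frac{\theta\, yh'}{\theta+\ell^2}\in[s/4,s],\qquad
\p_\theta^2(\theta h)=\frac{\theta y^2h''-2\ell^2yh'}{(\theta+\ell^2)^2}\le0 ,$$
which gives \eqref{Ps1}. The bounds \eqref{Ps2} follow from \eqref{om} and
$|\theta\,\p_\theta s|\le s/2$.

By \eqref{v} and \eqref{mot}, there is a universal $C_1$ with
\begin{equation}\label{mis}
v(\Phi_pz)\le C_1\big(d(z)+|p||z|^2+|p|^3\big)
\qquad\text{if } z,\Phi_pz\in\oO,\ |z|,|p|\le r_0 .
\end{equation}

\smallskip
\noindent{\bf Claim.} For $p\in T$ and $z$ as in \eqref{mis},
$$W(z,p):=v(\Phi_pz)-v(z)-\Psi(\psi(z),p)-C_1|p|^3\le0 .$$

The Claim implies the proposition. Take $z=t\nu$ with $0<t<r_0$, replace $p$ by
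$\sigma p$, divide by $|\sigma|$ and let $\sigma\to0$ from both sides. Since
$\psi(z)\le Ct$, we find
$$|\nabla v(z)\cdot Z_p(z)|\le CNt(|a|+\sqrt M|b|).$$
Moreover $|Z_p(z)-p|\le Ct|p|$, $|\nabla v|\le C$ and
$N\le K\eta^{-1}\gamma(M^{-1/2})\sqrt M$. This gives \eqref{tang} at $z$, and
the boundary point was arbitrary.

\smallskip
To prove the Claim, suppose that $W$ has a positive maximum at $(z,p)$, and let
$x:=\Phi_pz$. Then $p\ne0$ and $v(x)>0$, so $x\in\Omega$. By \eqref{bar},
$\Psi\ge cN(d(z)+|z|^2)|p|$. For large $K$, \eqref{mis} excludes $d(z)=0$ and
$|p|=r_0$, and Lemma \ref{lip} excludes $|z|=r_0$. The maximum is therefore
interior. Below, $\theta$, $s$ and the derivatives of $\Psi$ are evaluated at
$(\psi(z),p)$, and $\kappa:=\Psi_t$.

Let $R$ be the linear part of $\Phi_p$, and set
$$X:=R^TD^2u(x)R,\qquad E:=R^TD^2\ou(x)R-D^2\ou(z),\qquad
P:=-D_z^2W+|\Psi_{tt}|\,\nabla\psi\otimes\nabla\psi .$$
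Then $P\ge0$, $X\le MI$ and $F(X)=g(x)$. Computing $D^2_zW$, we find
$$(1+\kappa)D^2u(z)=X+P+\kappa S-E .$$
For large $K$ we have $\|E\|\le C|p|\le\tau\kappa$. Superadditivity and
\eqref{bar} now give
$$(1+\kappa)g(z)\ge F(X+P)+\kappa(g(z)+1).$$
In particular $F(X+P)\le C$, and
\begin{equation}\label{main}
F(X+P)-F(X)+\kappa\le g(z)-g(x)\le C\mu(s).
\end{equation}
We show in three cases that the left side of \eqref{main} is at least
$cK\mu(s)$. For large $K$ this is a contradiction.

\smallskip
\emph{Case 1: $s\ge r$.} By \eqref{Ps1},
$$\kappa\ge\frac{K\gamma(r)s}{8r}\ge\frac{K\mu(r)s}{8r}\ge\frac K8\mu(s).$$

\smallskip
\emph{Case 2: $s<r$ and $\psi(z)\le\ell s$.} Here $d(z)\le C\ell r=C\eta/M$. The
inner normal derivative of $v$ is nonnegative on $\p\Omega$, and
$\|D^2v\|\le2M$. So $\nabla v\cdot\nabla d\ge-C\eta$ at $z$, and therefore
$\nabla\psi\cdot\nabla d\ge\tau/2$ if $\eta$ is small. Since
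$\psi(z)/\ell\le s<r$, \eqref{om} gives
$$|\beta''(\psi(z))|\ge \frac{c\mu(s)}{\ell\gamma(r)s}.$$
By \eqref{Ps1},
$$P[\nabla d]\ge c|\Psi_{tt}|\ge\frac{cK\mu(s)}{r\ell}\ge cKM\mu(s),$$
and \eqref{gain1} with $Q=M$ gives the required bound.

\smallskip
\emph{Case 3: $s<r$ and $\psi(z)>\ell s$.} In this case
\begin{equation}\label{c3}
\theta\ge\ell s/2\ge s^2/2,\qquad |z|+|p|\le C\sqrt\theta .
\end{equation}
Let $e:=Z_p(z)/s$. We prove a lower bound for $P[e]$, and then an upper bound
for $X$ on a complex hyperplane close to $e$.

Move $x$ and $z$ independently along their common orbit. With
$V(\sigma):=v(\Phi_{\sigma p}z)$ and $\sigma_0:=1+\sigma_1-\sigma_2$, the
function
\begin{align*}
w(\sigma_1,\sigma_2)&:=W(\Phi_{\sigma_2p}z,\sigma_0p)\\
&\phantom{:}=V(1+\sigma_1)-V(\sigma_2)
-\Psi\big(\psi(\Phi_{\sigma_2p}z),\sigma_0p\big)-C_1\sigma_0^3|p|^3
\end{align*}
has a local maximum at the origin. Put $\dot\psi:=Z_p\cdot\nabla\psi(z)$. The
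equation $w_2=0$ reads
$$V'(0)+\kappa\dot\psi=\Psi'+3C_1|p|^3.$$
By \eqref{mot}, $|\dot\psi-V'(0)|\le C|p||z|$. Hence, by \eqref{Ps2} and
\eqref{c3},
$$|\dot\psi|\le Cs(\sqrt\theta+N\theta).$$
Since $\nabla_zW=0$ and $w_{11}-2w_{12}+w_{22}\le0$,
$$s^2P[e]\ge-D_z^2W[Z_p]=-(w_{11}+2w_{12}+w_{22})\ge-4w_{12}.$$
Here $w_{12}=\Psi''-\Psi'_t\dot\psi+6C_1|p|^3$. Using \eqref{Ps2} and \eqref{c3}
again, we get
$$P[e]\ge4N\theta\big(|\omega''(s)|-C(\theta^{-1/2}+N+\ell^{-1})\big).$$
Each of $\theta^{-1/2}$, $N$ and $\ell^{-1}$ is at most $\sqrt{2\eta/(rs)}$. By
\eqref{om}, for small $\eta$,
\begin{equation}\label{Pe}
P[e]\ge N\theta|\omega''(s)|\ge cK\mu(s)\,\frac{\theta}{rs}.
\end{equation}

Next keep $z$ fixed and vary $p$. For $q\in T$ let
$$\Lambda q:=R^T\frac{d}{d\sigma}\Big|_{\sigma=0}\Phi_{p+\sigma q}z
=q+O\big((|z|+|p|)|q|\big).$$
Since $\omega''\le0$ and $|\nabla v|\le C$, the inequality $D_p^2W\le0$ yields
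$$X[\Lambda q]\le C|q|^2+\frac{N\theta}{s}|q|_\theta^2 .$$
If $r_0$ is small, $\Lambda$ is close to the inclusion of $T$. Its image is then
a real hyperplane with a unit normal $\tilde\nu$ satisfying
$|\tilde\nu-\nu|\le C(|z|+|p|)\le C\sqrt\theta$. Let
$\tilde H:=\{\tilde\nu,J\tilde\nu\}^\perp$. If $\Lambda q\in\tilde H$, then
$|q\cdot J\nu|\le C\sqrt\theta|q|$, so $|q|_\theta\le C|\Lambda q|$. Thus
$$X\le C(1+N\theta/s)I\quad\text{on }\tilde H .$$
Also $|e|\le C$, and
$$\dist(e,\tilde H)\le|b|/s+C\sqrt\theta\le C\sqrt{\theta+\ell^2}.$$
The denominator in \eqref{gain2} is therefore at most
$$C\Big(1+\frac{N\theta}s+M\theta\Big)\le \frac{C\theta}{rs},$$
where we used $\theta\ge rs/2$, $N\le1/r$ and $M\le1/(rs)$. Together with
\eqref{Pe}, this gives $F(X+P)-F(X)\ge cK\mu(s)$.

The Claim follows, and with it the proposition.
\end{proof}

\section{Global $C^{1,1}$ estimates}\label{global}

We first turn Proposition \ref{key} into an expansion at each boundary point.
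This is the only place where \eqref{A3} is used.

\begin{proposition}\label{exp}
If $M$ is larger than a universal constant, then for $x_0\in\p\Omega$ and
$x\in\oO$,
$$|u(x)-u(x_0)-\nabla u(x_0)\cdot(x-x_0)|\le C\e M|x-x_0|^2 .$$
\end{proposition}

\begin{proof}
Take $x_0=0$, with $\nu,T,H$ as before. We may assume $\e\le1$. Let
$$v_\nu:=\nabla v(0)\cdot\nu\in[0,C],\qquad
q(z):=\tfrac{\delta}{16}|z|^2+\e M(z\cdot J\nu)^2 .$$

In a universal ball $B_{r_1}$, the level set $\{d=t\}$ is a graph
$\{y+\phi_t(y)\nu: y\in T\}$ with $\phi_t(0)=t$, $\nabla\phi_t(0)=0$ and
$\|D^2\phi_t\|\le C$. Join $t\nu$ to a point $z=y+\phi_t(y)\nu$ by the path
lying over the segment $[0,y]$. Its velocity $\xi$ satisfies $|\xi|\le C|z|$ and
$|\xi\cdot J\nabla d|\le|z\cdot J\nu|+C|z|^2$. Integrating \eqref{tang}, we
obtain for $d(z)=t\le c/(\e M)$
\begin{equation}\label{lev}
|v(z)-v(t\nu)|\le C\e t\big(\sqrt M|z|+M|z\cdot J\nu|+M|z|^2\big)
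\le\tfrac12q(z)+C_2\e Mt^2 .
\end{equation}
Put $\Theta:=(C_2+4)\e M$. Then $\Theta\ge\sqrt M$.

\smallskip
\noindent{\bf Claim.} For a small universal $c_1$,
$$|v(t\nu)-v_\nu t|\le3\Theta t^2\qquad\text{if }0<t\le c_1/\Theta .$$

The Claim and \eqref{lev} give $|v(z)-v_\nu\, z\cdot\nu|\le C\Theta|z|^2$ for
$|z|\le c_1/\Theta$. For larger $|z|$ the same bound follows from Lemma
\ref{lip}. Adding the Taylor expansion of $\ou$ proves the proposition.

Suppose that the Claim fails at $t_1$, so that
$\pm(v(t_1\nu)-v_\nu t_1)>3\Theta t_1^2$ for one choice of sign. With this sign,
consider
$$W:=\pm(v-v_\nu d)+q-\Theta t_1d-\Theta d^2
\qquad\text{on }\{0\le d\le t_1\}\cap\overline B_{r_1}.$$
We have $W\ge0$ on $\{d=0\}$, and $W>0$ on $\{d=t_1\}$ by \eqref{lev}. Also
$W(t\nu)<0$ for small $t>0$. So $W$ has a negative minimum at a point $z$ with
$0<t:=d(z)<t_1$. From $W(z)\le W(t\nu)$ and \eqref{lev} we get
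$q(z)\le C\Theta t_1^2$. Thus
$$\Theta|z|^2\le C(\Theta t_1)^2\le Cc_1^2 .$$
In particular $z$ is an interior point, and $D^2W(z)\ge0$.

If the sign is $-$, taking the trace gives $\Delta u(z)\le C+2\e M-2\Theta<0$.
This contradicts admissibility.

If the sign is $+$, let $X_0:=D^2\ou(0)+v_\nu D^2d(0)$. This matrix is bounded
and agrees with $D^2u(0)$ as a quadratic form on $T$. At $z$ we have
$2\nabla d\otimes\nabla d\ge\nu\otimes\nu-C|z|^2I$. So, for small $c_1$,
$$D^2u(z)\ge X_0-\tfrac\delta2I+\Theta\,\nu\otimes\nu-2\e M\,J\nu\otimes J\nu .$$
Since $(J\nu\otimes J\nu)^c=(\nu\otimes\nu)^c$, it follows that
$$(D^2u(z))^c\ge\big(X_0-\tfrac\delta2I+\tfrac\Theta2\,\nu\otimes\nu\big)^c .$$
By \eqref{A3}, $\sigma_{j-1}((X_0-\frac\delta2I)|_H)\ge c$ for $1\le j\le k$.
Hence, by \eqref{rank1}, for large $M$ the matrix on the right lies in $\Gamma$
and its $\sigma_k$ exceeds $\delta^{-1}$. This contradicts the equation.
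\end{proof}

\begin{proof}[Proof of Theorem \ref{C11}]
Suppose that $M$ is large, and let $m:=M/(4n)$. Let $h_0$ be a small universal
constant, chosen below. Consider all segments $[x,y]\subset\oO$ of length
$h\le h_0$ and all points $z\in[x,y]$. With $a=|z-x|$ and $b=|y-z|$, put
$$G:=b\,u(x)+a\,u(y)-h\,u(z)+\Pi(a,b),$$
where
$$\Pi(a,b):=ab\,\vartheta(a+b),\qquad
\vartheta(h):=-\frac{mh}2\Big(1-\frac{\gamma(h)}{2\gamma(h_0)}\Big).$$

\smallskip
\noindent{\bf Claim.} If $M$ is larger than a universal constant, then $G\le0$.

Letting $a=b\to0$ in the Claim gives $D^2u\le mI$. As $\Delta u>0$, this implies
$M\le(2n-1)m<M$, which is absurd. So the Claim proves the theorem.

Suppose that $G$ has a positive maximum. At the maximum $a,b>0$ and
$$\frac{u(y)-u(z)}b-\frac{u(z)-u(x)}a>\frac{mh}4 .$$
With $e:=(y-x)/h$, the oscillation of $\p_eu$ on $[x,y]$ thus exceeds $mh/4$. By
Lemma \ref{lip}, $h<h_0$ when $M$ is large.

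The segment cannot contain a point $x_0\in\p\Omega$. Otherwise, subtract from
$u$ its tangent plane at $x_0$. On the segment the difference is bounded by
$C\e Mh^2$, by Proposition \ref{exp}, and its second derivative is bounded by
$M$. Interpolating on subintervals of length $\sqrt\e\,h$, we see that its first
derivative is at most $C\sqrt\e Mh$ in absolute value. This is less than $mh/8$
for large $M$, a contradiction.

We may therefore translate the three points together, which gives
$$P:=hD^2u(z)-bD^2u(x)-aD^2u(y)\ge0 .$$
We may also move them separately along their line. With $U(s):=u(z+se)$, the
function
$$(s_3-s_2)U(s_1)+(s_2-s_1)U(s_3)-(s_3-s_1)U(s_2)+\Pi(s_2-s_1,s_3-s_2)$$
has a local maximum at $(-a,0,b)$. Let $-A$ be its Hessian there. Then $A\ge0$
and $\sum_{i,j}A_{ij}=P[e]$. The terms containing $U$ cancel in the sum of the
three mixed derivatives, so
$$\sum_{i<j}A_{ij}=\Pi_{aa}-\Pi_{ab}+\Pi_{bb}
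=h\vartheta'-\vartheta+ab\,\vartheta''\ge\frac{mh\mu(h)}{4\gamma(h_0)}.$$
Summing the inequalities $A_{ii}+A_{jj}\ge2A_{ij}$ gives
$\tr A\ge\sum_{i<j}A_{ij}$. Hence
$$P[e]\ge3\sum_{i<j}A_{ij}\ge\frac{cMh\mu(h)}{\gamma(h_0)}.$$
Let $X:=(bD^2u(x)+aD^2u(y))/h$, so that $D^2u(z)=X+P/h$. By concavity,
$F(X)\ge(bg(x)+ag(y))/h$. Now \eqref{gain1} with $Q=M$ gives
$$\mu(h)\ge F(X+P/h)-F(X)\ge \frac{c\mu(h)}{\gamma(h_0)}.$$
This is false for a small universal $h_0$, and the Claim is proved.
\end{proof}

\section{Global $C^{2,\alpha}$ estimates}\label{schauder}

We use two known results. The first is the solvability of the smooth problem.

\begin{theorem}[{\cite[Theorem 1.1]{CP}; see also \cite{Li}}]\label{smooth}
Let $\Omega\subset\C^n$ be a smooth bounded domain and $0<f\in C^\infty(\oO)$.
Let $w\in C^\infty(\oO)$ be admissible with $\sigma_k(D^2w)\ge f$. Then there is
a unique admissible $u\in C^\infty(\oO)$ with $\sigma_k(D^2u)=f$ in $\Omega$ and
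$u=w$ on $\p\Omega$.
\end{theorem}

The second is the global estimate for uniformly elliptic equations
\cite[Theorem 1.4(b)]{SS}. Suppose that $\tilde F$ is concave and uniformly
elliptic with $\tilde F(0)=0$, that $\p\Omega$ and $\varphi$ are $C^{2,\alpha}$,
and that $g\in C^\alpha(\oO)$. Then a solution of $\tilde F(D^2u)=g$ with
$u=\varphi$ on $\p\Omega$ is bounded in $C^{2,\alpha'}(\oO)$, for some
$\alpha'>0$, in terms of these data and $\|u\|_{L^\infty}$.

The passage from $C^{1,1}$ to $C^{2,\alpha}$ is standard; see \cite{YW,Ly}.

\begin{lemma}\label{boot}
In Theorem \ref{C11}, suppose that $\Omega$ and $u$ are smooth and that
$\mu(t)=C't^\alpha$ with $0<\alpha<1$. Then $\|u\|_{C^{2,\alpha}(\oO)}\le C$.
\end{lemma}

\begin{proof}
By Theorem \ref{C11}, $D^2u$ takes values in a universal compact set
$\mathcal K\subset\Gamma$. The operator
$$\tilde F(X):=\min_{Y\in\mathcal K}\tr(DF(Y)X)$$
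is concave, uniformly elliptic on real symmetric matrices, and equal to $F$ on
$\mathcal K$. Hence $\|u\|_{C^{2,\alpha'}(\oO)}\le C$.

Fix $x_0\in\oO$ and let $A:=DF(D^2u(x_0))$. Then $\tr(AD^2u)=g+E(D^2u)$, where
$E(X)=\tr(AX)-F(X)$. Since $DE$ vanishes at $D^2u(x_0)$, for small $r$ we have
$$[E(D^2u)]_{\alpha;\Omega\cap B_{2r}(x_0)}\le
Cr^{\alpha'}[D^2u]_{\alpha;\Omega}.$$
The linear Schauder estimate, applied to $u$ times a cutoff function, gives
$$[D^2u]_{\alpha;\Omega\cap B_r(x_0)}\le
Cr^{\alpha'}[D^2u]_{\alpha;\Omega}+C(r),$$
where the first constant is independent of $r$. Take the supremum over $x_0$,
and fix $r$ small to absorb the first term on the right.
\end{proof}

In both remaining theorems, uniqueness follows from the comparison principle.

\begin{proof}[Proof of Theorem \ref{sub}]
Choose smooth functions $w_j\to\ou$ in $C^2(\oO)$ with $w_j=\varphi$ on
$\p\Omega$. To do so, mollify $\ou$ and subtract the boundary error, extended
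constantly along normals and cut off. For large $j$ the $w_j$ are admissible,
and there are smooth $f_j\to f$, converging uniformly and bounded in $C^\alpha$,
with $f/2\le f_j\le\sigma_k(D^2w_j)$. Theorem \ref{smooth} gives smooth
solutions $u_j\ge w_j$ with data $f_j,\varphi$.

Let $\rho$ be a smooth function that vanishes on $\p\Omega$ and satisfies
$\rho\ge cd$ in $\Omega$. Fix $\eta>0$ such that $\ou-\eta\rho$ is admissible.
For $j_0$ large, $w:=w_{j_0}-\eta\rho$ is smooth and admissible, and
$w\le w_j\le u_j$ for all $j\ge j_0$. So \eqref{A2} holds for every $u_j$ with
the fixed function $w$.

Let $\bar u$ be the solution given by Theorem \ref{smooth} with boundary values
$\varphi$ and a constant right hand side smaller than $f/2$ and
$\sigma_k(D^2w)$. Then $w\le u_j\le\bar u$, with equality on $\p\Omega$. For
functions with boundary values $\varphi$, the tangential Hessian at a boundary
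point is an affine function of the normal derivative. Hence $D^2u_j|_H$ is a
convex combination of $D^2w|_H$ and $D^2\bar u|_H$. This gives \eqref{A3} with
$\delta$ independent of $j$.

By Lemma \ref{boot}, the $u_j$ are bounded in $C^{2,\alpha}(\oO)$. A subsequence
converges in $C^2(\oO)$ to the desired solution.
\end{proof}

For $C^3$ data we need a direct proof of \eqref{A3}. It adapts the upper barrier
method of \cite{CNS}.

\begin{lemma}\label{nondeg}
Let $\rho,\varphi\in C^3(\C^n)$. Suppose that $\Omega=\{\rho>0\}$ is bounded,
that $\nabla\rho\ne0$ on $\p\Omega$, and that $(D^2\rho)^c<0$ on $\oO$. Then
every admissible solution $u\in C^2(\oO)$ of \eqref{DP} satisfies \eqref{A3}.
The constant $\delta$ depends only on $n$, positive bounds for $f$, the bounds
in these hypotheses, and the moduli of continuity of $D^3\rho$ and $D^3\varphi$.
\end{lemma}

\begin{proof}
In this proof, constants depend on the quantities just listed. For large $A$ the
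function $\varphi-A\rho$ is a subsolution, so $|\nabla u|\le C$ on $\p\Omega$.
Let $0\in\p\Omega$. Adding a bounded multiple of $\rho$ to $\varphi$, we may
assume $\nabla\varphi(0)=\nabla u(0)$. Then $D^2\varphi(0)|_H=D^2u(0)|_H$.

Put $\Sigma:=-(D^2\rho(0))^c>0$ and
$$\zeta(z):=\nabla\rho(0)\cdot z+\tfrac12(D^2\rho(0)+\Sigma)[z].$$
The function $\zeta$ is pluriharmonic, and $\zeta\ge\rho+c|z|^2$ in a fixed ball
$B_{r_1}$. For small $r$, the set $U:=\Omega\cap B_{r_1}\cap\{\zeta<r^2\}$ lies
in $B_{Cr}$, and $\rho\le r^2$ on it. Its boundary is contained in
$\p\Omega\cup\{\zeta=r^2\}$. Let $H_z:=\{\nabla\zeta,J\nabla\zeta\}^\perp$, and
choose smooth unitary matrices $R(z)$ with $R(0)=I$ and $R(z)H=H_z$.

Suppose that \eqref{A3} fails at $0$. Separate $(D^2u(0)-\delta I)|_H$ from the
open convex cone $\Gamma'$. We obtain a real symmetric matrix $G\ge0$, commuting
with $J$ and with range in $H$, such that
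$$\tr G=1,\qquad \tr(GD^2\varphi(0))\le\delta,\qquad
\tr(GY)>0\ \text{ whenever }Y|_H\in\Gamma'.$$
Define $\mathcal Lw:=\tr(RGR^TD^2w)$. In $\overline U$ we have
$$\mathcal Lu>0,\qquad \mathcal L\rho\le-c,\qquad
\mathcal L\zeta=\mathcal L(\zeta^2)=0 .$$
Since $RGR^T\nabla\zeta=0$ and $\nabla\rho-\nabla\zeta=-\Sigma z+O(|z|^2)$, for
any vector $p$ we have
$$\mathcal L\big((p\cdot z)\rho\big)
=-\big(\tr(G\Sigma)p+2\Sigma Gp\big)\cdot z+O(|p||z|^2).$$
The matrix $\tr(G\Sigma)I+2\Sigma G$ has a bounded inverse, because
$\tr(G\Sigma)\ge c$ and $\Sigma G$ is conjugate by $\Sigma^{1/2}$ to a
nonnegative matrix. So we can choose a bounded $p$ that cancels the linear term
of $\mathcal L\varphi$. Then $w_0:=\varphi+(p\cdot z)\rho$ satisfies
$\mathcal Lw_0\le\delta+o(|z|)$, with a uniform $o(|z|)$. Given a small
$\eta>0$, choose $r\le\eta$ and then $\delta$ so small that
$$\mathcal Lw_0\le\eta r\quad\text{in }\overline U .$$

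For a large constant $C_3$, the function $h:=u-w_0-C_3\eta r\rho$ satisfies
$\mathcal Lh>0$ and vanishes on $\p\Omega$. Suppose that it has a positive
maximum over $\overline U$ at $z$. Then $z$ is a local maximum of $h$ on a level
set of $\zeta$. So $D^2h-tD^2\zeta\le0$ on $H_z$ for some Lagrange multiplier
$t$, and $\mathcal Lh(z)\le0$, a contradiction. Therefore
$$u\le w_0+C_3\eta r\rho\quad\text{in }\overline U .$$

It follows that
$$w:=w_0+(C_3+1)\frac\eta r\,\zeta^2-\eta r\rho$$
lies above $u$ on $\p U$. At $0$ it equals $u$ and has a smaller inner normal
derivative. Hence $u-w$ has an interior maximum at some $z\in U$. There
$Y:=D^2w(z)\ge D^2u(z)$, so $Y\in\Gamma$ and $\sigma_k(Y)\ge c$.

The form $Y':=Y|_{H_z}$ is bounded and belongs to $\Gamma'$, and
$Y^c\le C(1+\eta/r)I$. The block diagonal part of $Y^c$ with respect to
$H_z\oplus H_z^\perp$ is the average of two unitary conjugates of $Y^c$. By
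concavity and \eqref{mac},
$$\sigma_k(Y)\le C(1+\eta/r)\sigma_{k-1}(Y')+\sigma_k(Y')
\le C(1+\eta/r)\sigma_{k-1}(Y').$$
By the choice of $G$, the form $Y'-\mathcal Lw(z)I$ is not in $\Gamma'$. As
$\sigma_{k-1}$ vanishes on $\p\Gamma'$, we get
$$\sigma_{k-1}(Y')\le C\mathcal Lw(z)\le C\eta r .$$
Thus $c\le C(\eta r+\eta^2)\le C\eta^2$, which is false for small $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{psc}]
Choose a $C^3$ defining function $\rho$ as in Lemma \ref{nondeg}, and extend
$\varphi$ and $f$ to $\C^n$. Mollify to get $\rho_j,\varphi_j,f_j$. Add to
$\rho_j$ constants tending to zero so that the smooth domains
$\Omega_j:=\{\rho_j>0\}$ contain $\Omega$. For large $j$, these data satisfy the
hypotheses of Lemma \ref{nondeg} uniformly, and the $f_j$ are bounded in
$C^\alpha$.

For a fixed large $A$, the functions $\varphi_j-A\rho_j$ are admissible
subsolutions, bounded in $C^3$. Theorem \ref{smooth} gives smooth solutions
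$u_j$ in $\Omega_j$. They satisfy \eqref{A1} and \eqref{A2} uniformly, and also
\eqref{A3} by Lemma \ref{nondeg}. By Lemma \ref{boot}, the norms
$\|u_j\|_{C^{2,\alpha}(\overline\Omega_j)}$ are bounded. A subsequence converges
in $C^2(\oO)$ to an admissible solution of \eqref{DP} that obeys the same bound.
\end{proof}

\end{document}
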